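\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CN}{\mathcal N}
\newcommand{\CI}{\mathcal I}
\newcommand{\BD}{\mathbf D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\title[Kinetic limits of cubic NLS on $\R^2$]{Kinetic limits of the cubic nonlinear
Schr\"odinger equation on $\R^2$ and the rigidity of interaction Morawetz inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all compactly supported phase space limits of weakly nonlinear, high frequency
solutions of the defocusing cubic nonlinear Schr\"odinger equation (NLS) in 2d. A time dependent
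distribution of positions and velocities is such a limit if and only if it conserves mass, momentum
and energy locally. It follows that an interaction Morawetz action which is monotone at all masses
must be affine in each momentum, and that the constant in the local smoothing estimate is unbounded
as the mass grows. The proof realizes an elastic collision of two particles by sweeping four waves
slowly through resonance. The error of this construction is then cancelled exactly by faint fast
waves placed in the initial data, so that the construction need not be stable.
\end{abstract}
\maketitle

\section{Introduction}

We consider the defocusing $L^2$-critical initial value problem
\begin{equation}\label{nls}
iu_t+\Delta u=|u|^2u,\qquad u(0,x)=u_0(x),\qquad (t,x)\in\R\times\R^2 .
\end{equation}
Its solutions conserve the mass $M=\|u\|_{L^2}^2$, the momentum and the energy. Global existence
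below the energy space was first proved by Bourgain \cite{bo}. The range of regularities was widened
by the $I$-method \cite{ckstt02}, and then by combining it with interaction Morawetz inequalities
\cite{fg}, \cite{cgt}. Finally Dodson \cite{do} proved that all $L^2$ solutions are global and
scatter, with $\|u\|_{L^4(\R\times\R^2)}\le C(M)$.

These arguments control large solutions through the local conservation laws. The main tool
\cite{ckstt04}, \cite{cgt2}, \cite{pv} is the interaction Morawetz action
\begin{equation}\label{action}
\iint \nabla a(x-y)\cdot\Im(\bar u\nabla u)(x)\,|u(y)|^2\,dx\,dy ,\qquad a\ \text{convex}.
\end{equation}
The mass does not bound this quantity. For rough data it has to be truncated in frequency, and the
truncated action is only almost monotone \cite{cgt}. One would like a better monotone quantity, for
example one bounded by the mass alone. More generally one would like to know what restrictions,
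other than the conservation laws, the equation places on the motion of a large solution in phase
space. We show that for weakly nonlinear waves of high frequency there are none.

Let $u$ have mass $M>0$, and think of $1/h$ as its typical frequency. Put
$\psi(t,x)=M^{-1/2}u(ht/2,x)$ and $\theta=hM/2$. Then \eqref{nls} becomes
\begin{equation}\label{sc}
ih\psi_t+\tfrac{h^2}{2}\Delta\psi=h\theta|\psi|^2\psi,\qquad \|\psi(t)\|_{L^2}=1 .
\end{equation}
The joint distribution of position and velocity is given by the Husimi probability measure
$$\mu_h[\psi]=(2\pi h)^{-2}\Big|(\pi h)^{-1/2}\int\psi(y)\,e^{-iv\cdot y/h-|y-x|^2/2h}dy\Big|^2dx\,dv .$$
A sequence of Schwartz class solutions $\psi_n$ of \eqref{sc}, with parameters $h_n\to0$ and
$\theta_n>0$, is called \emph{weakly nonlinear} on an open interval $J_0$ if
\begin{equation}\label{wnl}
\sup_n\sup_{t\in J}\|h_n^2\Delta\psi_n(t)\|_{L^2}<\infty,\qquad
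h_n\theta_n\|\psi_n\|_{L^\infty(J\times\R^2)}^2\to0
\end{equation}
for each compact $J\subset J_0$. The second condition says that the amplitude of $u$ is small
compared with its frequency. Our main result is the following.

\begin{thm}\label{main}
Let $J_0$ be a bounded open interval. Let $(f_t)_{t\in J_0}$ be a weakly measurable family of
probability measures on $\R^2_x\times\R^2_v$, all supported in one compact set. The following are
equivalent.
\begin{enumerate}
\item[(i)] There is a weakly nonlinear sequence of solutions such that
$\mu_{h_n}[\psi_n(t)]\to f_t$ weakly for almost every $t\in J_0$.
\item[(ii)] For $\phi=1,v_1,v_2,|v|^2$ we have, in the sense of distributions on $J_0\times\R^2$,
\begin{equation}\label{laws}
\partial_t\int\phi(v)f_t(x,dv)+\nabla_x\cdot\int v\,\phi(v)f_t(x,dv)=0 .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The system \eqref{laws} is very underdetermined. It holds for any finite system of point particles
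with elastic collisions. It holds for every compactly supported solution of a discrete velocity
Boltzmann equation, and for its time reversal. It also holds for every bounded, compactly supported
weak solution of the Euler equations of a planar monatomic gas, whether or not the entropy condition
is satisfied. (Distribute $v$ uniformly on the circle with the given mean and variance.) All of
these are therefore limits of smooth global solutions of \eqref{nls}.
\end{rem}

The theorem has two consequences for a priori estimates. For a continuous function
$\phi(x,v;y,w)$, symmetric in its two groups of variables, define
$\mathcal M_\phi[\psi]=\iint\phi\,d\mu_h[\psi]\,d\mu_h[\psi]$. The action \eqref{action} corresponds
to $\phi=\nabla a(x-y)\cdot(v-w)$.

\begin{cor}\label{rigid}
Let $|\phi|\lesssim(1+|v|)(1+|w|)$. Suppose that
$$\liminf_{n\to\infty}\big(\mathcal M_\phi[\psi_n(t)]-\mathcal M_\phi[\psi_n(s)]\big)\ge0
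\qquad(-1<s<t<1)$$
for every weakly nonlinear sequence on $(-1,1)$. Then $\phi$ is affine in $v$ and in $w$.
\end{cor}

In particular a bounded $\phi$ with this property does not depend on the velocities. So no frequency
truncation of \eqref{action} is monotone up to an error whose relative size is small uniformly in
the mass.

\begin{cor}\label{smooth}
As $u$ ranges over the nonzero Schwartz class solutions of \eqref{nls},
$$\sup\ \|u_0\|_{L^2}^{-2}\int_\R\int_{|x|\le1}\big||\nabla|^{1/2}u\big|^2dx\,dt=\infty .$$
\end{cor}

For the free equation this supremum is finite \cite{cs}. For \eqref{nls} it is finite on each set of
bounded mass, by \cite{do}.

We turn to earlier work. If $\theta_n\to0$, the limits are the solutions of the free transport
equation \cite{lp}. For fixed $\theta$, Carles, Dumas and Sparber \cite{cds} justified a system of
transport equations coupled through rectangles of frequencies, and that system is our starting point.
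For $\theta=1/h$ and a single phase, the limit is the isentropic Euler system as long as it stays
smooth \cite{gr}; see \cite{ca} for several phases. It is known that a Wigner measure need not be
determined by its initial value \cite{cfms}. On the torus, chains of rectangles produce particular
transfers of energy to high frequencies \cite{ckstt10}, and random data lead to the wave kinetic
equation \cite{dh}. Theorem \ref{main} is close in spirit to the $h$-principle for the Euler
equations \cite{ds}, \cite{sw}, but here the approximating solutions are smooth and are determined
by their data. Tao \cite{ta} realized prescribed stress-energy tensors by designing the nonlinearity
of a system, whereas our equation is fixed. We know of no earlier characterization of these limits.

The proof has three ingredients. First, a solution of \eqref{laws} is close to a finite system of
particles with binary elastic collisions. Second, we represent each particle by a small cloud of
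waves, and give all clouds the same anisotropic quadratic phase. This phase sweeps the four waves of
each collision through resonance at a prescribed time. A slow sweep transfers almost all the mass
from the incoming waves to the outgoing ones. Such adiabatic conversion is familiar in nonlinear
optics \cite{pa}, \cite{di}. It gives an approximate solution of the transport system with error
$O(\theta^{-N})$.

The available stability estimate loses a factor $e^{C\theta}$, so this accuracy is not enough. The
third ingredient is to leave the approximate solution unchanged, and to add faint fast waves whose
cubic interaction reproduces its error exactly. The use of high frequency waves to generate new
forces comes from control theory \cite{as} and convex integration \cite{ds}. Here these waves are
part of the initial data.

Section 2 fixes notation and reduces the problem to the transport system. Section 3 constructs the
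approximate collisions, and Section 4 removes their error. Section 5 proves Theorem \ref{main} and
its corollaries.

\section{Notation}

We write $A\lesssim B$ for $A\le CB$, and put $\la a\ra=(1+|a|^2)^{1/2}$ and
$D_v=\partial_t+v\cdot\nabla_x$. The bounded Lipschitz distance between measures is denoted by $d$.

\begin{defn}
A \emph{network} consists of finitely many \emph{modes} $j$ with velocities $v_j\in\R^2$, and an
ordered list of \emph{collisions}. A collision has two inputs, labelled $1,3$, and two outputs,
labelled $2,4$, with
$$v_{2},v_4=\tfrac12(v_1+v_3)\pm\tfrac12\mathcal R(v_1-v_3)$$
for some rotation $\mathcal R$. The pairs $\{1,3\}$ and $\{2,4\}$ are its \emph{diagonals}. Each mode
is either \emph{free} or an output of exactly one collision. Inputs are free modes or outputs of
earlier collisions, and the input pair is never a diagonal of an earlier collision.
\end{defn}

Different modes may have the same velocity. The \emph{transport system} of a network is
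\begin{equation}\label{T}
iD_{v_j}a_j=\theta\CN_j(a),\qquad \CN_j(a)=W_j(a)a_j+2\sum a_ka_l\overline{a_{j'}},
\end{equation}
where $W_j(a)=2\sum_k|a_k|^2-|a_j|^2$. The sum in \eqref{T} runs over the collisions with diagonals
$\{j,j'\}$ and $\{k,l\}$.

A network is \emph{generic} if its velocities are distinct, and if
\begin{equation}\label{right}
(v_j-v_k)\cdot(v_l-v_k)=0,\qquad j,l\ne k,
\end{equation}
holds only when $\{j,l\}$ is one diagonal of a collision and $k$ lies on the other. The next lemma is
in the manner of \cite{ckstt10}.

\begin{lem}\label{generic}
Every network can be made generic by an arbitrarily small change of the free velocities and the
rotations.
\end{lem}

\begin{proof}
The velocities are real analytic functions of these parameters. So it suffices to show that no
forbidden relation holds identically. We use induction on the last collision that creates one of the
modes in the relation. If all the modes are free the claim is clear. Otherwise let $a,b$ be the inputs
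of that collision. As its rotation varies, its outputs run antipodally over the circle $\mathcal C$
with diameter $v_av_b$, and all earlier velocities stay fixed. It follows first that no two velocities
agree identically.

Suppose now that \eqref{right} holds identically, so that $j,k,l$ are distinct. If only $j$, or only
$l$, is an output of this collision, then $\mathcal C$ lies in a line. If $k$ and one of $j,l$ are
outputs, averaging \eqref{right} over the rotation shows that $\mathcal C$ is a point. Both cases are
impossible.

If $j,l$ are the outputs, then $v_k\in\mathcal C$. Either $k\in\{a,b\}$, which is allowed, or $a,k,b$
satisfy \eqref{right}. In the second case $\{a,b\}$ is an earlier diagonal by induction, which is
excluded.

If only $k$ is an output, then $v_jv_l$ is a diameter of $\mathcal C$. Either $\{j,l\}=\{a,b\}$, which
is allowed, or $j,a,l$ satisfy \eqref{right}. In the second case an earlier collision has diagonals
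$\{j,l\}$ and $\{a,a'\}$. Then $v_{a'}=v_j+v_l-v_a=v_b$, so $a'=b$, and this is again excluded.
\end{proof}

The following is a special case of the analysis in \cite{cds}.

\begin{lem}\label{wkb}
Fix $\theta$, a generic network, and a smooth compactly supported solution of \eqref{T} on a compact
time interval $J$. There are Schwartz class solutions $\psi_h$ of the equation in \eqref{sc} such
that, as $h\to0$ and uniformly on $J$,
$$\|\psi_h\|_{L^\infty}\lesssim1,\qquad \|h^2\Delta\psi_h\|_{L^2}^2\to\sum|v_j|^4\|a_j\|_{L^2}^2,
\qquad \mu_h[\psi_h]\to\sum|a_j|^2dx\otimes\delta_{v_j}.$$
\end{lem}

\begin{proof}
Insert $\sum a_je^{i\varphi_j/h}$, with $\varphi_j=v_j\cdot x-|v_j|^2t/2$, into the equation divided
by $h$. The phase $\varphi_j-\varphi_k+\varphi_l$ satisfies the dispersion relation exactly when
$(v_j-v_k)\cdot(v_l-v_k)=0$. By genericity these terms add up to \eqref{T}. Each of the other cubic
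terms is removed by adding a constant multiple of
$ha_j\bar a_ka_le^{i(\varphi_j-\varphi_k+\varphi_l)/h}$. What remains is $O(h)$ in the norm
$\|\la h\nabla\ra^2\psi\|_{L^2}+\|\hat\psi\|_{L^1}$. This is an algebra norm, uniformly in $h$, and
the linear flow preserves it. By Gronwall's inequality the exact solution with the same data stays
within $O(h)$ in this norm. The three conclusions follow.
\end{proof}

\section{The almost collision}

We first study one collision, with modes $1,2,3,4$, in the presence of any number of other modes,
called spectators. Define
\begin{gather*}
N_1(\vartheta,b)=2e^{-i\vartheta}b_2b_4\bar b_3,\qquad N_3(\vartheta,b)=2e^{-i\vartheta}b_2b_4\bar b_1,\\
N_2(\vartheta,b)=2e^{i\vartheta}b_1b_3\bar b_4,\qquad N_4(\vartheta,b)=2e^{i\vartheta}b_1b_3\bar b_2,
\end{gather*}
and $N_j=0$ for spectators. Let $P_j=N_j$ for $j=1,3$ and $P_j=-N_j$ otherwise, so that
$i\partial_\vartheta P_j=N_j$.

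\subsection{Passage through resonance.}
Fix $c\neq0$. For $\epsilon>0$ consider the ordinary differential equation
\begin{equation}\label{ode}
i\dot b_j=W_j(b)b_j+N_j(\Phi,b),\qquad \Phi=\epsilon c(\tau-\tau_*)^2+\text{const}.
\end{equation}
Write $I_j=|b_j|^2$ and $Z=e^{i\Phi}b_1b_3\bar b_2\bar b_4$. The intensities of the spectators are
conserved, and so are
$$\alpha=I_1+I_4,\qquad \beta=I_3+I_4,\qquad \sigma=I_2-I_4 .$$
With $I=I_4$ and $F(I)=I(\sigma+I)(\alpha-I)(\beta-I)=|Z|^2$, a direct computation gives
\begin{equation}\label{red}
\dot I=4\Im Z,\qquad \dot Z=i(\dot\Phi+\alpha+\beta-\sigma-4I)Z+2iF'(I).
\end{equation}

\begin{lem}\label{adiab}
Consider a sequence of solutions of \eqref{ode} on intervals $[\tau_-,\tau_+]$, with $\epsilon\to0$
and $\epsilon(\tau_\pm-\tau_*)\to\pm\infty$. Suppose that $I_4(\tau_-)\to0$, and that
$\alpha,\beta,\sigma$ have positive limits, the first two being different. Then
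$I_4(\tau_+)-\min(\alpha,\beta)\to0$.
\end{lem}

\begin{proof}
All constants below are uniform along the sequence. Let $m=\min(\alpha,\beta)$ and
$\varsigma=\operatorname{sgn}c$. Use $s=\varsigma(\dot\Phi+\alpha+\beta-\sigma)$ as the time
variable, so that $\dot s=\epsilon':=2|c|\epsilon$. Put
$$\mathcal H=4\varsigma\Re Z+sI-2\varsigma I^2,\qquad G(I)=4\sqrt{F(I)}+sI-2\varsigma I^2 .$$
Then $\mathcal H\le G(I)$, and $d\mathcal H/ds=I$ by \eqref{red}.

The function $\sqrt F$ is the product of $\sqrt{I(\sigma+I)}$ and $\sqrt{(\alpha-I)(\beta-I)}$. Both
are concave on $[0,m]$, the first with slope at least $1$ and the second with slope at most $-1$. Hence
$(\sqrt F)''\le-2$ and $G''\le-4$. Since $F$ has simple zeros at $0$ and $m$, we also have
$-G''\gtrsim I^{-3/2}+(m-I)^{-3/2}$. Thus $G$ has a unique maximum point $I_*(s)\in(0,m)$, with
$0<dI_*/ds\le1/4$. Moreover $I_*\lesssim s^{-2}$ for $s\le-1$, and $m-I_*\lesssim s^{-2}$ for
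$s\ge1$. Integrating the bound for $G''$ from $I_*$ gives $|G'(I)|\gtrsim\la s\ra|I-I_*|$. Therefore,
with $G_*=G(I_*)$,
\begin{equation}\label{coerc}
e:=G_*-\mathcal H\gtrsim\la s\ra(I-I_*)^2,\qquad \frac{de}{ds}=I_*-I .
\end{equation}

Eliminating $\Re Z$ from \eqref{red}, we find $\ddot I=p(I)-(s-4\varsigma I)e$, where
\begin{align*}
p(I)&=(s-4\varsigma I)(G_*-sI+2\varsigma I^2)+8F'(I)\\
&=\tfrac12\tfrac{d}{dI}\big[(G-G_*)(8\sqrt F+G_*-G)\big].
\end{align*}
The second expression shows that $p(I_*)=0$ and that
$\omega^2:=-p'(I_*)=-4\sqrt{F(I_*)}\,G''(I_*)$ is positive. The first shows that $p''=O(\la s\ra)$
and
$$\omega^2=(s-4\varsigma I_*)^2+16\varsigma\sqrt{F(I_*)}-8F''(I_*)=s^2+O(\la s\ra).$$
Using $G'(I_*)=0$ we also get $d\omega^2/ds=O(\la s\ra)$. By Taylor's formula and \eqref{coerc},
$$I_*-I=\omega^{-2}\big(\ddot I+se+O(e)\big).$$
So $\tilde e=e-\epsilon'\omega^{-2}\dot I$ satisfies
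$$\frac{d\tilde e}{ds}=\Big(\frac{s}{\la s\ra^2}+O(\la s\ra^{-2})\Big)\tilde e+O(\epsilon'\la s\ra^{-3}).$$
Gronwall's inequality bounds $|\tilde e|/\la s\ra$ by a constant times the sum of $\epsilon'$ and its
initial value. That value tends to zero, because $e/\la s\ra\lesssim|I-I_*|+\la s\ra^{-1}$. By
\eqref{coerc}, $I-I_*\to0$ uniformly on $[\tau_-,\tau_+]$, and the lemma follows.
\end{proof}

\begin{lem}\label{poly}
Fix $\epsilon$ and $B$. There is $C_0$ such that, along any solution of \eqref{ode} with $|b|\le B$,
the linearized equation has a propagator of norm $O(K^{C_0})$ between any two times with
$|\tau-\tau_*|\le2K$, for all $K\ge1$.
\end{lem}

\begin{proof}
Take $\tau_*=0$. Bounded times are harmless. For large $|\tau|$ put $\nu=\dot\Phi$ and
$$\tilde b=b-\nu^{-1}P(\Phi,b),\qquad \tilde I_j=I_j\pm\frac{4\Re Z}{\nu+I_1+I_3-I_2-I_4},$$
with the plus sign for outputs, the minus sign for inputs, and no correction for spectators. Regard
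$W_j$ as a function of the intensities. By \eqref{ode} and \eqref{red},
$$i\dot{\tilde b}_j=W_j(\tilde I)\tilde b_j+O(|\tau|^{-1}),\qquad \dot{\tilde I}_j=O(\tau^{-2}).$$
The remainders are functions of $(\tau,b)$ whose $b$-derivatives obey the same bounds. Let $X$ and
$Y$ be the norms of the variations of $\tilde b$ and $\tilde I$. Then $X$ is comparable to the norm of
the variation of $b$. Since $W_j$ is real, $|\dot X|\lesssim Y+X/|\tau|$ and
$|\dot Y|\lesssim X/\tau^2$. So the logarithmic derivative of $X+|\tau|Y$ is $O(1/|\tau|)$.
\end{proof}

\subsection{The collision of two clouds.}
Now let $\theta\to\infty$, and let $v_1,\dots,v_4$ be the vertices of a nondegenerate rectangle. Put
$\delta=1/\theta$, $\tau=\theta t$ and $\BD_j=\partial_\tau+\delta v_j\cdot\nabla_x$. We study
\begin{equation}\label{pde}
i\BD_jb_j=W_j(b)b_j+N_j(\Phi,b),\qquad\Phi=\epsilon c\tau^2 .
\end{equation}
We write $A=O_\kappa(w)$ if $|\partial_x^\gamma A|\le C_\gamma w\,\theta^{\kappa|\gamma|}$ for all
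$\gamma$. A \emph{state of class $\kappa$} is a family $b_j=A_je^{i\theta\Psi_j}$, with $\Psi_j$ real
and $A_j,\Psi_j=O_\kappa(1)$.

An error is \emph{negligible} if any prescribed number of its derivatives can be made
$O(\theta^{-N})$, for any prescribed $N$, by running the iterations below long enough. The number of
iterations affects constants but not the classes. An \emph{approximate solution} has negligible
error, and its derivatives of order $n\le7$ in $(t,x)$ are $O(\theta^{2n})$. Suppose that two
approximate solutions on adjacent time intervals agree at the junction up to a negligible error. By
the equation their time derivatives do so too, and a negligible correction joins them into one
approximate solution.

\begin{prop}\label{gate}
Fix $\epsilon$, $B$ and $t_1>0$, and let $r$ be small compared with $t_1\min_{j<k\le4}|v_j-v_k|$. There
is $L\ge1$, depending only on $\epsilon,c,B$ and the number of modes, with the following property. Let
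$0<\kappa\le1/(4L)$ and $K=\theta^{2\kappa}$. At time $t=-t_1$ take a state of class $\kappa$ with
$|b|\le B$ and $b_4=0$, each $b_j$ being supported within $r$ of $tv_j$.

Then \eqref{pde} has an approximate solution on $|t|\le t_1$ that starts from this state, up to a
negligible error, and ends in a state of class $L\kappa$. Each $b_j$ stays supported within $4r$ of
$tv_j$, and a spectator that vanishes initially stays zero. Moreover, up to errors that tend to zero
uniformly as $\theta\to\infty$:
\begin{enumerate}
\item[(a)] for $\tau\le-K$, and for $\tau\ge K$, each $|b_j|^2$ is constant on the lines of velocity $v_j$;
\item[(b)] for $|\tau|\le K$ and each $x$, the $|b_j|^2$ are the intensities of a solution of
\eqref{ode} with $|\tau_*|\lesssim\theta^\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1: away from resonance.}
Consider one of the intervals $[-\theta t_1,-K]$ and $[K,\theta t_1]$, and let $\tau_0$ be its left
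endpoint. Put $\kappa'=\kappa$ on the first interval and $\kappa'=L\kappa$ on the second. Suppose
that at $\tau_0$
\begin{equation}\label{data}
b_j=A_je^{i\theta\Psi_j},\quad A_j=O_{\kappa'}(1),\quad\Psi_j=O_\kappa(1),\quad
\Psi_1+\Psi_3=\Psi_2+\Psi_4 .
\end{equation}
We look for a solution of the form
$$b_j=e^{i\Theta_j}U_j(\tau,x,\Omega),\qquad\Omega=\Phi+\Theta_1+\Theta_3-\Theta_2-\Theta_4,$$
where $U_j(\tau,x,\vartheta)$ is $2\pi$-periodic in $\vartheta$. With $\nu=\dot\Phi$ and
$\varrho_j=\BD_j\Omega-\nu$, it suffices to solve
\begin{equation}\label{prof}
i\BD_jU_j+i(\nu+\varrho_j)\partial_\vartheta U_j=\big(\BD_j\Theta_j+W_j(U)\big)U_j+N_j(\vartheta,U).
\end{equation}
Write $U=V+\nu^{-1}P(\vartheta,V)+Y$, where $V$ is the mean of $U$ in $\vartheta$. The derivative of
$N_j(\vartheta,\cdot)$ at $V$ in the direction $P(\vartheta,V)$ equals $\omega_j(V)V_j$ with
$\omega_j$ \emph{real}. For example
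$\omega_4=4(|V_1V_2|^2+|V_2V_3|^2-|V_1V_3|^2)$. Define the real phases by
\begin{equation}\label{phase}
\BD_j\Theta_j=-W_j(V)-\nu^{-1}\omega_j(V),\qquad\Theta_j(\tau_0)=\theta\Psi_j .
\end{equation}
The mean and the oscillating part of \eqref{prof} then become
\begin{gather}
i\BD_jV_j=E_j(V,Y),\label{mean}\\
i\nu\,\partial_\vartheta Y_j=E_j'(V,Y)-i(\varrho_j\partial_\vartheta+\BD_j)\big(\nu^{-1}P_j(\vartheta,V)+Y_j\big).\label{osc}
\end{gather}
Here $E_j$ is the mean of a polynomial in $V,Y,\nu^{-1},e^{i\vartheta}$ and their conjugates, each
term of which contains $Y$, $\bar Y$ or $\nu^{-2}$. Similarly $E'_j$ is the oscillating part of a
polynomial each term of which contains $Y$, $\bar Y$ or $\nu^{-1}$. Since $\Omega(\tau_0)=\Phi(\tau_0)$,
the initial condition is
\begin{equation}\label{init}
V=A-\nu^{-1}P(\vartheta,V)-Y\qquad\text{at }\tau=\tau_0,\ \vartheta=\Phi(\tau_0).
\end{equation}

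In this step, $O_{\kappa'}(w)$ includes the same bounds for all derivatives in $\tau$ and
$\vartheta$. Put $w(\tau)=\theta^\kappa+\delta|\tau-\tau_0|\theta^{\kappa'}$. On both intervals
\begin{equation}\label{gain}
\sup\frac{w}{|\tau|}+\int\frac{w}{\tau^2}\,d\tau\lesssim\theta^{-\kappa}.
\end{equation}
If $V=O_{\kappa'}(1)$, then \eqref{phase} gives $\varrho_j=O_{\kappa'}(w)$. A change
$O_{\kappa'}(\eta)$ in $V$ changes $\varrho_j$ by $O_{\kappa'}(\eta w)$.

We iterate, starting from $Y=0$ and the solution of $\BD_jV_j=0$ with data $A_j$. Given $(V,Y)$,
compute $\Theta$ from \eqref{phase}. Next compute a new mean zero $Y$ from \eqref{osc}, with the old
pair on the right. Then compute a new $V$ from \eqref{mean} and \eqref{init}, with the old $V$ and the
new $Y$ on the right.

The first step changes $Y$ by $O_{\kappa'}(w\tau^{-2})$ and $V$ by $O_{\kappa'}(\theta^{-\kappa})$.
Suppose that some step changes $V$ by $O_{\kappa'}(\eta)$ and $Y$ by
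$O_{\kappa'}(\eta\theta^\kappa w\tau^{-2})$. By \eqref{osc} and \eqref{gain}, the next step changes
$Y$ by $O_{\kappa'}(\eta w\tau^{-2})$. By \eqref{mean}, \eqref{init} and \eqref{gain}, it then changes
$V$ by $O_{\kappa'}(\eta\theta^{-\kappa})$. So each step gains $\theta^{-\kappa}$, and we obtain an
approximate solution. It satisfies (a), because $U$ differs from the first iterate by
$O(\theta^{-\kappa})$.

We record the supports. For $j\le4$ let $Q_j(t)$ be the square of half side $2r$ centred at $tv_j$,
with sides parallel to those of the rectangle. Then $Q_1\cap Q_3=Q_2\cap Q_4$. Suppose that $A_j$ is
supported in $Q_j$. The iteration keeps $U_j$ supported in $Q_j$, and keeps $P$ and $Y$ supported in
$Q_1\cap Q_3$. In particular $P=Y=0$ near $|t|=t_1$. The support of a spectator is only transported.

{\bf Step 2: the approach.}
At $t=-t_1$ we have $A_4=0$, so we may choose $\Psi_4$ to satisfy \eqref{data}. The iteration
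preserves the following form: $U_4$ is $e^{i\vartheta}$ times a function of $(\tau,x)$, and the other
$U_j$ do not depend on $\vartheta$. Hence at $\tau=-K$ the phase of $b_4$ is
$\Phi+\Theta_1+\Theta_3-\Theta_2$. So we arrive at a state of class $\kappa$ whose new phases $\Psi_j$
again satisfy $\Psi_1+\Psi_3=\Psi_2+\Psi_4$.

{\bf Step 3: the resonance.}
On $[-K,K]$ write
$$b_j=z_j\exp\big(i\theta\Psi_j(x-\delta(\tau+K)v_j)\big).$$
By Taylor's formula, \eqref{pde} becomes
$$i\BD_jz_j=W_j(z)z_j+N_j(\Phi^0+\Xi,z),\qquad \Phi^0=\Phi+(\tau+K)p(x),$$
with $p=O_\kappa(\theta^\kappa)$ and $\Xi=O_\kappa(\delta K^3)$. Let $z^0$ be the solution, with the
same data, of the equation obtained by dropping $\Xi$ and the terms $\delta v_j\cdot\nabla$. For each
$x$ this is \eqref{ode} with $|\tau_*|\lesssim\theta^\kappa$.

Take $C_0$ from Lemma \ref{poly}, for the bound $B+1$. Put $\Lambda=K^{C_0+3}$ and $L=6(C_0+3)$, so
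that $\Lambda^3=\theta^{L\kappa}$. Differentiating the equation and using Lemma \ref{poly}, we obtain
by induction
$$|\partial_x^\gamma z^0|\lesssim\Lambda^{2|\gamma|-1}\qquad(|\gamma|\ge1).$$
The same induction shows that the linearized equation along $z^0$, with zero data and a source
$O_{L\kappa}(\eta)$, has a solution $O_{L\kappa}(\Lambda\eta)$.

Now solve for $z-z^0$ by iteration. The sources are the transport term, the term due to $\Xi$, and the
terms at least quadratic in $z-z^0$. The first iterate is $O_{L\kappa}(\delta\Lambda^4)$, and each
further step gains $\delta\Lambda^5\le\theta^{-1/2}$. This gives an approximate solution that
satisfies (b). The iteration is local in $x$ and $\delta K\to0$. So for $j\le4$ the support of $b_j$
stays in $Q_j$, once we note that Step 2 could be run with the squares of half side $r$.

{\bf Step 4: the separation.}
At $\tau=K$ absorb the factor $\exp(i\theta\Psi_j(x-2\delta Kv_j)-i\theta\Psi_j(x))$, which is
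$O_{L\kappa}(1)$, into the amplitude. Then \eqref{data} holds with $\kappa'=L\kappa$, and Step 1
applies. At $t=t_1$ we have $b_j=V_je^{i\Theta_j}$, which is a state of class $L\kappa$.
\end{proof}

\subsection{Systems of particles.}
A \emph{particle system} on a compact interval $J$ consists of finitely many point particles of equal
mass, with total mass one. They move freely except for finitely many binary collisions, which occur
at distinct points of space-time, at times interior to $J$. Each collision replaces one diagonal of a
nondegenerate rectangle of velocities by the other. We denote by $p_t$ the empirical measure of
positions and velocities.

\begin{prop}\label{particles}
Given a particle system and $\eta_0>0$, there is a network, whose velocities are those taken by the
particles, with the following property. For all large $\theta$, \eqref{T} has an approximate solution
on a neighbourhood of $J$, supported in a fixed ball, such that
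$$\int_Jd\Big(\sum|a_j(t)|^2dx\otimes\delta_{v_j},\,p_t\Big)dt\le\eta_0 .$$
\end{prop}

\begin{proof}
Take one mode for each straight segment of a trajectory, and let $X_j(t)$ be the whole line that
contains it. The two outputs of a collision never meet again, so this defines a network.

{\bf The phases.}
Choose a quadratic form $q$ such that
$$c_R:=q(v_1)+q(v_3)-q(v_2)-q(v_4)\neq0$$
for every collision $R$. This is possible because $c_R$ is twice the bilinear form of $q$ evaluated on
two adjacent sides of the rectangle. Put $\phi_j(y)=q(y)+\xi_j\cdot y+s_j$, with $\xi_j=0$ and $s_j=0$
for free modes. Treat the collisions in order, and let $t_R$ be the time of $R$. Since $v_2\ne v_4$, we
can choose $\xi_2,\xi_4,s_2,s_4$, with $\xi_2+\xi_4=\xi_1+\xi_3$, so that
$$\phi_1(x-v_1t)+\phi_3(x-v_3t)-\phi_2(x-v_2t)-\phi_4(x-v_4t)=c_R(t-t_R)^2 .$$
Substitute $a_j=b_j\exp(i\epsilon\theta^2\phi_j(x-v_jt))$ in \eqref{T}. The terms coming from $R$
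then take the form they have in \eqref{pde}, with $c=c_R$ and $\tau=\theta(t-t_R)$.

{\bf The masses.}
Give the free modes distinct masses close to the mass of a particle. For each collision give mode $2$
a small initial mass $\sigma_R>0$, and mode $4$ the initial mass zero. Define $m_j(t)$ by the rule
that at time $t_R$
\begin{equation}\label{rule}
(m_1,m_2,m_3,m_4)=(\alpha,\sigma_R,\beta,0)\ \longmapsto\ (\alpha-m,\sigma_R+m,\beta-m,m),
\end{equation}
where $m=\min(\alpha,\beta)$. Choosing the $\sigma_R$ in turn, we can keep distinct the masses of the
modes that currently represent particles. In particular $\alpha\ne\beta$ in every collision. If the
initial masses are close enough to the particle mass and the $\sigma_R$ are small, then
$\sum m_j(t)\delta_{(X_j(t),v_j)}$ is uniformly as close to $p_t$ as we wish.

{\bf The clouds.}
Let $g$ be real, smooth and supported in the ball of radius $r$, with $\int g^2=1$. Start from
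$b_j=\sqrt{m_j}\,g(x-X_j)$. Let $n$ be the number of collision times. Choose $t_1$, and then $r$, so
small that the windows $|t-t_R|\le t_1$ for different times are disjoint, and that the tubes of radius
$4^nr$ about the lines $X_j$ have two properties. First, the four tubes of a collision are disjoint
outside its window. Second, two tubes meet in a window only if their lines meet at its central time.

Between windows all the rectangle terms vanish. There $|b_j|$ is transported, and the phase of $b_j$
changes by $-\theta\int W_j\,dt$ along its line. This preserves the class of a state. In a window we
apply Proposition \ref{gate} separately at each collision point, and use the explicit solution for the
remaining clouds. The amplitudes are bounded by a constant independent of $\epsilon$ and $\kappa$, by
(a), (b) and the conservation laws of \eqref{ode}. So one $L=L(\epsilon)$ serves for all collisions.
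If we start with the class $\kappa=L^{-n}/4$, the construction passes through all the windows.

We claim that, for $t$ not a collision time,
$$\lim_{\epsilon\to0}\limsup_{\theta\to\infty}\ \sup_x\big||b_j(t,x)|^2-m_j(t)g^2(x-X_j(t))\big|=0 .$$
By (a) it suffices to carry the claim across one collision, which we place at the origin. If it fails
there, it fails along a sequence with $\epsilon\to0$, $\epsilon(K-|\tau_*|)\to\infty$, and points $x$
at which $g^2(x)$ has a limit. If this limit is zero, all four intensities tend to zero. If it is
positive, then (b) and Lemma \ref{adiab} give exactly the rule \eqref{rule}. This proves the claim.
The proposition follows by taking $r$ small, then $\epsilon$ small, and then $\theta$ large.
\end{proof}

\section{The removal of the error.}

\begin{prop}\label{exact}
There is an absolute constant $N$ with the following property. Fix a network and a compact interval
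$J$. For large $\theta$ let $a_j$ be functions on a neighbourhood of $J\times\R^2$, supported in a
fixed ball, such that
$$\|a_j\|_{C^7}\lesssim\theta^{14},\qquad \|\mathsf e_j\|_{C^6}\lesssim\theta^{-N},\qquad
\mathsf e_j:=iD_{v_j}a_j-\theta\CN_j(a).$$
Then for all large $\theta$ there is a generic network that contains the old modes, with velocities
changed by at most $1/\theta$, and a smooth compactly supported solution $\tilde a$ of its transport
system on $J$, such that
$$\sup_{t\in J}\Big(\sum_{j\ \rm old}\big\||\tilde a_j|-|a_j|\big\|_{L^2}^2
+\sum_{j\ \rm new}\la v_j\ra^4\|\tilde a_j\|_{L^2}^2\Big)\le\frac1\theta .$$
\end{prop}

\begin{proof}
Multiply $a_j$ and $\mathsf e_j$ by a cutoff in time that equals one on $J$. They are then supported
in a fixed compact set $\mathcal K\subset\R^{1+2}$. Let $H=\theta^A$, where $A$ is a large absolute
constant, and put $\eta=H^{-4}$ and $N=20A$. Below, the exponents in $\theta^C$ are absolute and do
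not depend on $A$.

{\bf Step 1: the new modes.}
Let $w^1=(H,0)$ and $n_j=(w^1-v_j)/|w^1-v_j|$, and put
$$w_j^2=v_j+Hn_j^\perp,\qquad w_j^3=w^1+Hn_j^\perp .$$
For each old mode $j$ and each $k\in\Z$, add three modes $y^1_{jk},y^2_{jk},y^3_{jk}$ with velocities
$w^1,w^2_j,w^3_j$. Add also a collision with inputs $\{j,y^3_{jk}\}$ and outputs
$\{y^1_{jk},y^2_{jk}\}$. For the moment the network is infinite.

Put $\ell_j=n_j\cdot(x-v_jt)/R$, with a fixed $R$ so large that $|\ell_j|\le1$ on $\mathcal K$. Note
that $D_{w_j^2}\ell_j=0$ and that $D_{w^1}\ell_j$ is comparable to $H$. Let $\chi_j$ and $\chi_j'$ be
smooth cutoff functions of $\ell_j$. The first equals one for $|\ell_j|\le1$ and vanishes for
$|\ell_j|\ge2$. The second equals one for $|\ell_j|\le2$ and vanishes for $|\ell_j|\ge3$.

{\bf Step 2: the spaces.}
Let $\partial=H^{-1}D_{w^1}$. We use functions on $\R^{1+2}$ for which $\partial^nu$ is bounded and
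uniformly continuous for $n\le6$, with the algebra norms
$$\|u\|_k=\sum_{n\le6}\la k\ra^{-n}\sup|\partial^nu|,\qquad\|u\|=\|u\|_0\le\la k\ra^6\|u\|_k .$$
Fix $\zeta(t)\in C_0^\infty(\R)$ equal to one on $\mathcal K$ and on $J$. For $i=1,2,3$ let
$\CI_j^ig$ be the solution of $D_{w_j^i}u=\zeta g$ that vanishes for very negative $t$, where
$w_j^1=w^1$. The vector fields commute, and a line of speed comparable to $H$ spends time $O(1/H)$ in
$\mathcal K$. Therefore
\begin{equation}\label{int}
\|\CI^i_jg\|_k\lesssim\|g\|_k,\qquad\|\CI^i_jg\|_k\lesssim H^{-1}\|g\|_k\quad
\text{if }\operatorname{supp}g\subset\mathcal K .
\end{equation}
If $u_j$ is supported in $|\ell_j|\le3$, we expand it in a Fourier series along each line of velocity
$w^1$:
\begin{equation}\label{four}
u_j=\sum_k\hat u_{jk}e^{ik\ell_j}\quad(|\ell_j|\le\pi),\qquad
\partial\hat u_{jk}=0,\qquad|\hat u_{jk}|\lesssim\la k\ra^{-6}\|u_j\| .
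\end{equation}

{\bf Step 3: the equations.}
The unknowns are functions $u_j$ supported in $|\ell_j|\le3$ and functions $S_j$ supported in
$\mathcal K$, in the ball $\|u_j\|+\|S_j\|\le H^{-2/3}$. Put $\eta_k=\eta\la k\ra^{-2}$, and define the
real functions
\begin{gather*}
\Sigma=\sum_{j,k}\la k\ra^8|\hat u_{jk}|^2+4\theta\sum_j(\CI_j^3-\CI_j^1-\CI_j^2)\Im(\bar a_jS_j),\\
\mathcal V=\sum_j|a_j|^2+\sum_{j,k}\eta_k^2(\chi_j^2-1)+\eta^4\Sigma .
\end{gather*}
Let $E_j^i=\exp(-2i\theta\CI_j^i\mathcal V)$ and $E_j=E^1_jE_j^2\overline{E_j^3}$. We drop the index
$j$ and set
$$y_k^1=\eta\eta_kE^1z_k^1,\qquad y_k^2=\eta_k\chi E^2z_k^2,\qquad y_k^3=\eta_kE^3z_k^3,$$
where the $z_k^i$ solve
\begin{align}
z_k^1&=\la k\ra^6\hat u_k-i\theta\,\CI^1\big(2\la k\ra^{-2}\bar Ea\,z_k^3\overline{z_k^2}-|y_k^1|^2z_k^1\big),\notag\\
z_k^2&=e^{ik\ell}-i\theta\,\CI^2\big(2\eta\eta_k\bar Ea\,z_k^3\overline{z_k^1}-|y_k^2|^2z_k^2\big),\label{z}\\
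z_k^3&=1-i\theta\,\CI^3\big(2\eta\eta_kE\bar a\,z_k^1z_k^2-|y_k^3|^2z_k^3\big).\notag
\end{align}
Recall that $\chi=1$ on $\mathcal K$, and that $\chi$ and $\ell$ are constant on lines of velocity
$w^2$. So on $J$ the $y_k^i$ satisfy their equations in \eqref{T}, except that $\mathcal V$ stands in
the place of the total intensity. By \eqref{four},
\begin{equation}\label{source}
\sum_ky_k^1y_k^2\overline{y_k^3}=\eta^4\chi E\,(u+G),\qquad
G:=\sum_k\Big(\la k\ra^{-6}z_k^1z_k^2\overline{z_k^3}-\hat u_ke^{ik\ell}\Big).
\end{equation}
We shall solve
\begin{equation}\label{fix}
S_j=\frac{\mathsf e_j}{2\theta\eta^4}-\Sigma a_j,\qquad u_j=\bar E_jS_j-\chi_j'G_j .
\end{equation}

Suppose that this has been done. Then the sum in \eqref{source} equals $\eta^4S_j$ everywhere. The
derivatives of $|y^1_k|^2$, $|y_k^2|^2$ and $-|y_k^3|^2$ along their respective velocities are all
equal to $-4\theta\zeta\Im(\bar a\,y^1_ky^2_k\overline{y^3_k})$. Summing over $j$ and $k$, we see that
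the total intensity of all modes is $\mathcal V+\bar\rho$, where $\bar\rho=2\sum_{j,k}\eta_k^2$ is a
constant. The first equation in \eqref{fix} now reads, on $J$,
$$iD_{v_j}a_j=\theta\CN_j(a)+2\theta\eta^4\Sigma a_j+2\theta\sum_ky_{jk}^1y_{jk}^2\overline{y_{jk}^3}.$$
Hence, after every mode is multiplied by $e^{-2i\theta\bar\rho t}$, the functions $a_j$ and
$y^i_{jk}$ solve the enlarged system \eqref{T} exactly on $J$.

{\bf Step 4: the contraction.}
By \eqref{int} and \eqref{four},
$$\|\Sigma\|\lesssim\sum_j\big(\|u_j\|^2+\theta^CH^{-1}\|S_j\|\big),\qquad
\|E_j^i-1\|\le\theta^CH^{-1}.$$
The first terms on the right of \eqref{z} are $O(1)$ in $\|\cdot\|_k$. By \eqref{int}, \eqref{z} is a
contraction in this norm, and each $z_k^i$ differs from its first term by at most
$\theta^CH^{-1}\la k\ra^{-2}$. Since $\la k\ra^{-6}\|\cdot\|\le\|\cdot\|_k$, it follows that
$$\|G_j\|\le\theta^CH^{-1}\sum_k\la k\ra^{-2}.$$
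The same estimates for differences show that $E_j$ and $G_j$ are Lipschitz functions of $(u,S)$ with
constant $\theta^CH^{-1}$, and that $\Sigma$ is Lipschitz with constant $\theta^CH^{-2/3}$. Also
$\|\mathsf e_j\|/\eta^4\lesssim H^{-4}$.

Define a new $S$ by the first formula in \eqref{fix}. Then define a new $u$ by the second, using the
new $S$. This map sends the ball into the ball of radius $\theta^CH^{-1}$, and has Lipschitz constant
$\theta^CH^{-2/3}$. For $A$ large it is a contraction, and \eqref{fix} is solved.

{\bf Step 5: finitely many smooth modes.}
The sum of the sup norms of the new modes is $O(\eta)$, and all speeds are at most $2H$. At the
initial time of $J$, multiply the new modes by a cutoff that equals one for $|x|\le C_1H$ and vanishes
for $|x|\ge2C_1H$. Take the constant $C_1$ large in terms of $|J|$. By finite speed of propagation the
solution is unchanged for $|x|\le\frac23C_1H$. For $|x|\ge\frac13C_1H$ it depends only on data of size
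$O(\eta)$. There it exists and stays $O(\eta)$, since $\theta\eta^2\ll1$. We obtain a solution
supported in $|x|\lesssim H$, for which the quantity in the statement is $O(H^6\eta^2)=O(H^{-2})$.

Now fix $\theta$. The system is locally Lipschitz in the sum of the sup norms. A solution made of
compactly supported continuous functions therefore depends continuously on the data and on the
velocities. So, at an arbitrarily small cost, we may discard the triples with large $|k|$, smooth the
data, and apply Lemma \ref{generic}. The resulting solution is bounded and has smooth data, and hence
is smooth.
\end{proof}

\section{Proof of the main theorem and comments on further questions.}

\subsection{Proof of Theorem \ref{main}.}
\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)}]
Let $\mathcal W$ be the Wigner transform of $\psi$, with density $\rho$ and current $\mathbf j$. The
local conservation laws of \eqref{sc} are $\rho_t+\nabla\cdot\mathbf j=0$ and
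\begin{gather*}
\mathbf j_t+\nabla\cdot\int v\otimes v\,\mathcal W\,dv+\nabla(\tfrac12h\theta\rho^2)=0,\\
\partial_t\Big(\int|v|^2\mathcal W\,dv+h\theta\rho^2\Big)
+\nabla\cdot\Big(\int v|v|^2\mathcal W\,dv+2h\theta\rho\,\mathbf j\Big)=0 .
\end{gather*}
The Wigner and Husimi transforms have the same limits \cite{lp}. By the first condition in
\eqref{wnl}, the velocity moments of order at most three converge to those of $f_t$. By the second,
the terms containing $h\theta$ tend to zero in $L^1$. This gives \eqref{laws}.
\end{proof}

\begin{proof}[Proof that {\rm(ii)} implies {\rm(i)}]
Fix a compact interval $J\subset J_0$. We first approximate $f$ in $L^1(J;d)$ by particle systems
whose velocities lie in a fixed square.

{\bf Step 1: smoothing.}
The laws \eqref{laws} are invariant under space-time translations and Galilean boosts. Average $f$
over small transformations of this kind, with a smooth weight. We may thus assume that $f$ has a smooth
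nonnegative density $f(t,x,v)$ near $J$, with compact support.

{\bf Step 2: discrete velocities.}
Let $\Gamma$ be the set of points of $\omega\Z^2$ in a fixed square that contains the velocity support
in its interior. Piecewise bicubic interpolation provides a bounded, compactly supported function
$\varpi$, of integral one, such that
$\sum_{w\in\omega\Z^2}\varpi(\frac{v-w}\omega)\phi(w)=\phi(v)$ for all polynomials $\phi$ of degree at
most three. Let $\mathcal B$ be a ball that contains the spatial support of $f$ in its interior. Choose
$0\le\chi\in C_0^\infty(\R^2)$ with $\chi(x-wt)=1$ for $t\in J$, $x\in\mathcal B$ and $w$ in the
square. For $w\in\Gamma$ put
$$f_w(t,x)=\int f(t,x,v)\,\varpi\Big(\frac{v-w}\omega\Big)dv+\eta\,\omega^2\chi(x-wt).$$
The integral equals $\omega^2(f(t,x,w)+O(\omega))$. Take $\eta$ small, and then $\omega$ small. Then
$f_w\ge0$ everywhere, $f_w\ge\eta\omega^2/2$ on $\mathcal B$, and $\sum f_w\,dx\otimes\delta_w$ is
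close to $f$. The vector $Q=(D_wf_w)_{w\in\Gamma}$ is supported in $\mathcal B$. By \eqref{laws} it is
orthogonal to $1,w_1,w_2,|w|^2$.

{\bf Step 3: elementary collisions.}
For a nondegenerate rectangle $R$ in $\Gamma$ with a chosen input diagonal, let $e_R\in\R^\Gamma$ equal
$1$ at the outputs, $-1$ at the inputs, and $0$ elsewhere. Suppose that $\phi$ is orthogonal to every
$e_R$. The elementary squares of the grid give $\phi(w)=\phi_1(w_1)+\phi_2(w_2)$. The squares with
vertices $w\pm(\omega,0)$, $w\pm(0,\omega)$ then show that the second differences of $\phi_1$ and
$\phi_2$ equal the same constant. So $\phi$ is a combination of $1,w_1,w_2,|w|^2$. Reversing $R$
changes the sign of $e_R$. Hence
$$Q=\sum_Rq_R(t,x)\,e_R$$
with Lipschitz functions $q_R\ge0$ supported in $\mathcal B$.

{\bf Step 4: particles.}
Let $n$ be large. Use the time step $n^{-2}$ and the sites $n^{-2}\omega\Z^2$, so that a particle with
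velocity in $\Gamma$ moves from site to site. Initially put $\lfloor nf_w\rfloor$ particles of velocity
$w$ at each site. At each site and each interior time step, independently select at most one
collision, choosing $R$ with probability $q_R/n$.

Along a line of velocity $w$, the number of particles changes by a sum of independent variables with
values in $\{0,\pm1\}$. Up to a bounded error, the mean of this sum is $n$ times the change of $f_w$.
Its variance is $O(n)$. Only polynomially many lines and times are involved. By Bernstein's
inequality, there is an outcome in which all the particle numbers equal $nf_w+O(n^{2/3})$. These
numbers are positive in $\mathcal B$, so every selected collision can be carried out. After
normalizing the mass we have a particle system, which approximates $f$ as required.

{\bf Step 5: waves.}
Apply Proposition \ref{particles} with the accuracy $N$ of Proposition \ref{exact}. Then apply
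Proposition \ref{exact} with a large $\theta$, and Lemma \ref{wkb} with $h$ small in terms of all the
earlier choices. The mass of the resulting solution is close to one, and we normalize it by adjusting
$\theta$. For any $\eta_0>0$ we have found a solution of \eqref{sc} with $h\le\eta_0$ and
$$\int_Jd(\mu_h[\psi(t)],f_t)\,dt\le\eta_0,\qquad h\theta\|\psi\|_{L^\infty(J\times\R^2)}^2\le\eta_0,
\qquad\sup_J\|h^2\Delta\psi\|_{L^2}\le C,$$
where $C$ depends only on the support of $f$. Take $\eta_0=2^{-n}$ and let $J$ increase to $J_0$. This
gives (i).
\end{proof}

\subsection{Proofs of the corollaries.}
\begin{proof}[Proof of Corollary \ref{rigid}]
Let two particles of mass $\eta/2$ meet at the point $x$ at time zero, and exchange the diagonal
$v_1,v_3$ of a rectangle for $v_2,v_4$. Let a third particle, of mass $1-\eta$, move freely with
velocity $w$ and pass through $y$ at time zero. The resulting $f$ satisfies \eqref{laws}.

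Take the sequence given by Theorem \ref{main}. By \eqref{wnl}, $\mathcal M_\phi[\psi_n(t)]$ converges
to $\iint\phi\,df_t\,df_t$ for almost every $t$. Let $s\uparrow0$ and $t\downarrow0$ through such
times, divide by $\eta$, and let $\eta\to0$. With $\phi(v)=\phi(x,v;y,w)$ we obtain
$$\phi(v_2)+\phi(v_4)\ge\phi(v_1)+\phi(v_3).$$
Exchanging the diagonals gives equality. By Step 3 above, applied on dyadic grids, and by continuity,
$\phi(v)$ is a combination of $1$, the components of $v$, and $|v|^2$. The growth condition excludes
$|v|^2$. By symmetry the same holds in $w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
Let $e=(1,0)$. Let a particle of mass $1/2$ move with unit speed back and forth between the points
$\pm e/2$, for a time $n$. At each turning point let it meet a new particle of mass $1/(2n)$, which
comes from the opposite direction with speed $n$, and let both particles reverse their velocities.
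Each such event conserves mass, momentum and energy. We use $n$ light particles, so the total mass is
one and \eqref{laws} holds.

Take the sequence given by Theorem \ref{main}, and let $u$ be the solution of \eqref{nls} that
corresponds to its member $\psi$. Then
$$\|u_0\|_{L^2}^{-2}\int\!\!\int_{|x|\le1}\big||\nabla|^{1/2}u\big|^2dx\,dt
=\frac12\int\!\!\int_{|x|\le1}\big||h\nabla|^{1/2}\psi\big|^2dx\,dt .$$
By Fatou's lemma, the lower limit of the right side along the sequence is at least
$\frac12\int\!\int_{|x|<1}|v|\,df_t\,dt\ge n/4$. Since $n$ is arbitrary, the corollary follows.
\end{proof}

\subsection{Comments.}
The construction gives no rate, because $h$ is chosen last. It also makes the potential energy vanish
in the limit. For these reasons Theorem \ref{main} does not decide whether the constant $C(M)$ in
\cite{do} grows polynomially with the mass. Corollary \ref{rigid} only rules out one natural route to
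such a bound, namely a monotone two-particle quantity controlled by the mass. We also do not know the
analogue of Theorem \ref{main} for $\theta=1/h$, where the potential energy adds a pressure to
\eqref{laws}.

\end{document}
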